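\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Hi}{Hi}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\partial}

\title{Finite time blow up for generalized KP-II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every integer $p\ge5$ we construct finite energy solutions to the generalized KP-II equation with nonlinearity $u^{p+1}$ which blow up in finite time. They are built from a self similar solution to gKdV without oscillating tails, whose blow up time is allowed to depend on the transverse variable.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\ge1$ be an integer. The generalized Kadomtsev-Petviashvili equations on $\R^2$ are
\begin{equation}\label{gkp}
\d_x\big(u_t+u_{xxx}+(u^{p+1})_x\big)\pm u_{yy}=0,
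\end{equation}
KP-II with the plus sign and KP-I with the minus sign. Solutions which do not depend on $y$ are given by the generalized KdV equation. The flow preserves
\[
\int u^2\,dx\,dy\quad\text{and}\quad\int\frac12u_x^2\mp\frac12(\d_x^{-1}u_y)^2-\frac{u^{p+2}}{p+2}\,dx\,dy,
\]
and the scaling $\lambda^{2/p}u(\lambda^3t,\lambda x,\lambda^2y)$ shows that $p=4/3$ is $L^2$ critical.

Local solutions were constructed by Ukai \cite{Uk}, Saut \cite{Sa} and I\'orio and Nunes \cite{IN}. Bourgain \cite{Bo} proved global existence for KP-II with $p=1$. For KP-I a virial identity in the transverse variable forces blow up when $p\ge4$, see Turitsyn and Falkovich \cite{TF} and Saut \cite{Sa}, and Liu \cite{Li} extended this to smaller powers. For KP-II the quadratic part of the energy is indefinite and this argument fails. There is also no localized solitary wave which could concentrate, by de Bouard and Saut \cite{BS}. Simulations by Klein and Saut \cite{KS} and Klein and Peter \cite{KP} nevertheless indicate blow up for large powers. To our knowledge, blow up of a finite energy solution to generalized KP-II has not been proved for any $p$.

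For gKdV, Martel and Merle \cite{MM} proved blow up at the critical power $p=4$. Bona and Weissler \cite{BWe} found self similar solutions, which do not have finite energy. Koch \cite{Ko} observed that the oscillating tail can be removed by attaching the profile to a generalized Scorer function at infinity. In this way he obtained finite energy profiles for $p$ slightly larger than $4$, and Lan \cite{La} used them to construct stable blow up in that range. See \cite{FM} for a recent account of the supercritical case.

Here we prove that generalized KP-II has solutions which blow up in finite time, for all integers $p\ge5$ (Theorem \ref{main}). The starting point is Koch's selection of the non-oscillating branch. A self similar solution with such a profile is smooth up to the blow up time away from the origin. The same selection can be made for the linearized equation, in every degree of homogeneity. This allows us to bend the blow up time in the direction $y$ and to correct the resulting error to high order.

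The operator $\d_x^{-1}\d_y^2$ carries the singularity instantly along the line $y=0$. We keep the corrections smooth on one side of the singular point only, and on the other side we accept an error which is not small. It does no harm because all linear waves of KP-II travel in the same direction in $x$.

Several tools come from elsewhere. Solving backwards from the blow up time goes back to Merle \cite{Me} and Bourgain and Wang \cite{BW}. Blow up times which depend on the space variable appear in Cazenave, Martel and Zhao \cite{CMZ}, and the lifting of a singularity to higher dimensions in Collot, Merle and Rapha\"el \cite{CMR}. The weighted estimate is a version of Kato's \cite{Ka}, used for KP-II by de Bouard and Martel \cite{BM}. Resonances are treated by residues as in Kondrat'ev \cite{Kon}.

The results are stated in Section \ref{sec:problem}. Section \ref{sec:reduction} derives blow up from the existence of an approximate solution. Section \ref{sec:infinity} studies the profile equation near infinity. Since the range of \cite{Ko} contains no integer, Section \ref{sec:shooting} supplies the profile by a shooting argument. We invert the linearized operator in Section \ref{sec:linear} and build the approximate solution in Section \ref{sec:approx}.

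\section{The blow up problem}\label{sec:problem}

From now on we take the plus sign in \eqref{gkp} and write
\[
f(u)=u^{p+1},\quad m=\frac2p,\quad \mathcal E(u)=\big(u_t+u_{xxx}+f(u)_x\big)_x+u_{yy}.
\]
Let $X^s$ be the space of $u\in H^s(\R^2)$ with $\d_x^{-1}u\in H^s(\R^2)$. Its elements have finite energy. We use the following local theory \cite{IN,Sa,Uk}. For $s\ge4$ and data in $X^s$ there is a unique local solution which is continuous with values in $X^s$. It can be continued as long as its $H^s$ norm is bounded, and higher regularity persists.

With $\tau=T-3t$, the function $\tau^{-m/3}v(\xi)$, $\xi=-x\tau^{-1/3}$, solves gKdV if and only if
\begin{equation}\label{profile}
v'''+f(v)'-\xi v'-mv=0.
\end{equation}
We call $W$ a symbol of order $\mu$ if $|W^{(j)}(\xi)|\le c_j(1+|\xi|)^{\mu-j}$ for all $j$. Asymptotic expansions are understood in the sense of symbols.

\begin{theorem}\label{thm:profile}
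For every $p>4$ there is a positive solution $v$ to \eqref{profile} on $\R$ with
\begin{equation}\label{expansion}
v(\xi)\sim|\xi|^{-m}\sum_{n\ge0}c_n^\pm|\xi|^{-3n}\qquad\text{as }\xi\to\pm\infty.
\end{equation}
\end{theorem}

We fix such a profile and a large integer $k$, and define for $t<0$
\begin{equation}\label{ansatz}
\tau=y^{2k}-3t,\qquad u_0=\tau^{-m/3}v(-x\tau^{-1/3}),\qquad\eta=\frac1{10(p+1)}.
\end{equation}
Note that $\eta<m/3$. Below $\d^\alpha$ denotes derivatives in $x$ and $y$. Constants hidden in $\lesssim$ may depend on all parameters, but not on the variables. Most of the work goes into the following statement.

\begin{theorem}\label{approx}
Let $p\ge5$ and $s\ge4$ be integers. There is $C_0=C_0(p,s)$ with the following property. For every $N\in\mathbb N$ and all sufficiently large $k$ there are $t_0<0$ and
\[
\Psi\in C([t_0,0);C^{s+6}(\R^2))\cap C^1([t_0,0);C^{s+2}(\R^2)),
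\]
supported in $|x|\le3$, $|y|\le1$, such that
\[
\tilde u=\Psi_{xx}\quad\text{and}\quad r=\Psi_{xt}+\tilde u_{xx}+f(\tilde u)+\Psi_{yy}
\]
satisfy, for $|\alpha|\le s+1$,
\begin{align}
|\d^\alpha\tilde u|&\le C_0|t|^{-\frac{m+|\alpha|}3}\ \text{ if }x\le1,&|\d^\alpha\tilde u|&\lesssim|t|^{-\eta}\ \text{ if }x\ge1,\label{ubound}\\
|\d^\alpha r|&\lesssim|t|^N\ \text{ if }x\le2,&|\d^\alpha r|&\lesssim|t|^{-2/3}\ \text{ if }x\ge2,\label{rbound}
\end{align}
and
\begin{equation}\label{close}
|\tilde u-u_0|+|t|^{1/3}|\d_x(\tilde u-u_0)|\lesssim|t|^{-\eta}.
\end{equation}
\end{theorem}

It leads to our main result.

\begin{theorem}\label{main}
Let $p\ge5$ and $s\ge4$ be integers. For all sufficiently large $k$ there are $t_0<0$ and a solution $u\in C([t_0,0);X^s)$ to the generalized KP-II equation with
\[
\|u(t)-u_0(t)\|_{L^\infty}\lesssim|t|^{-\eta}.
\]
It blows up at $t=0$, and
\[
\lim_{t\to0}(3|t|)^{\frac2{3p}}\|u(t)\|_{L^\infty}=\max v,\qquad\|u_x(t)\|_{L^2}\gtrsim|t|^{-\frac16-\frac2{3p}+\frac1{4k}}.
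\]
\end{theorem}

The regularity of the data is arbitrary but finite. We make no claim about stability, and the method says nothing about $p\le4$.

\section{Theorem \ref{approx} implies Theorem \ref{main}}\label{sec:reduction}

\subsection{The weighted estimate}
Let $N\ge s+1$, to be fixed below, and let $t_n\nearrow0$. Let $u_n$ be the solution with $u_n(t_n)=\tilde u(t_n)\in X^{s+4}$. The difference $z=u_n-\tilde u$ vanishes at $t_n$ and satisfies
\begin{equation}\label{zeq}
-z_t=z_{xxx}+\d_x^{-1}z_{yy}+\big(f(\tilde u+z)-f(\tilde u)\big)_x+r_x.
\end{equation}
We choose a smooth nonincreasing function $\varphi(x)$ which is $1$ for $x\le1$ and $0$ for $x\ge2$. For $|t|<1$ we set
\[
\omega_j=|t|^{-2(N-j/3)\varphi(x)},\qquad Z^2=\sum_{|\alpha|\le s}\int\omega_{|\alpha|}|\d^\alpha z|^2\,dx\,dy.
\]
Let $Z_-^2$ be the contribution of $x\le1$. We go backwards from $t_n$ as long as $Z\le1$. Then $\|z\|_{H^s}\le1$, and the derivatives of $z$ up to order $s-2$ are bounded by a constant which depends only on $s$.

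The weights are nonincreasing in $x$. For $\omega=\omega_{|\alpha|}$ and $w=\d^\alpha z$ we therefore have
\[
\begin{split}
2\int\omega w(w_{xxx}+\d_x^{-1}w_{yy})&=\int\omega_x\big(3w_x^2+(\d_x^{-1}w_y)^2\big)-\int\omega_{xxx}w^2\\
&\le c\big|\log|t|\big|^3Z^2.
\end{split}
\]
This is the only place where the sign in \eqref{gkp} matters.

Apply $\d^\alpha$ to the nonlinear term in \eqref{zeq}. One term is $f'(u_n)w_x$. It contributes $-\int(\omega f'(u_n))_xw^2$. Every other term is a product of $p+1$ derivatives of $\tilde u$ and $z$ of total order $|\alpha|+1$. It contains $z$, and its highest derivative $\d^\gamma z$ has order $|\gamma|\le|\alpha|$. The remaining derivatives of $z$ in the product have order at most $s-2$. By \eqref{ubound} and $pm=2$, the product is bounded by
\[
C|t|^{-1-\frac{|\alpha|-|\gamma|}3}|\d^\gamma z|\ \text{ if }x\le1,\qquad c|t|^{-p\eta}|\d^\gamma z|\ \text{ if }x\ge1,
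\]
where $C$ depends only on $p$ and $s$. On $x\le1$ the factor $|t|^{-(|\alpha|-|\gamma|)/3}$ turns $\omega_{|\alpha|}^{1/2}$ into $\omega_{|\gamma|}^{1/2}$, and $\omega_{|\alpha|}\le\omega_{|\gamma|}$ everywhere.

By \eqref{rbound} the $L^2$ norm of $\omega^{1/2}\d^\alpha r_x$ is $O(|t|^{-2/3})$. Finally $-\d_t\omega_j=-2(N-j/3)\varphi\,\omega_j/|t|$. Altogether
\[
-\frac d{dt}Z^2\le\frac{C_1-2(N-s/3)}{|t|}Z_-^2+c|t|^{-2/3}(Z^2+Z),
\]
with $C_1=C_1(p,s)$. We fix $N\ge C_1+s+1$ and obtain $Z\lesssim|t|^{1/3}$. After decreasing $|t_0|$, independently of $n$, this improves the assumption $Z\le1$. Hence $u_n$ exists on $[t_0,t_n]$.

\subsection{The limit}
The function $\d_x^{-1}z$ solves the linear KP-II equation with source $-(f(u_n)-f(\tilde u))-r$. By the bounds above this source is $O(|t|^{-2/3})$ in $H^s$. The linear flow is unitary, and thus
\[
\|u_n(t)-\tilde u(t)\|_{X^s}\lesssim|t|^{1/3}
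\]
uniformly in $n$. The equation bounds $\d_tu_n$ in $H^{s-3}$ on compact time intervals. A subsequence therefore converges locally uniformly to a solution $u$ on $[t_0,0)$ which obeys the same estimate. By the $L^2$ estimate for differences it agrees with the solution of the local theory, so $u\in C([t_0,0);X^s)$.

The $L^\infty$ statements follow from \eqref{close}. For the lower bound on $u_x$ we integrate over $|x|\le|t|^{1/3}$, $|y|\le|t|^{1/(2k)}$ and use \eqref{close} again. This proves Theorem \ref{main}.

\section{The profile equation near infinity}\label{sec:infinity}

Let $a$ be a real symbol of order $-2$ on $\R$. For $z\in\mathbb C$ we consider
\begin{equation}\label{Lz}
L_zW:=W'''+(aW)'-\xi W'+zW=G
\end{equation}
with a Schwartz function $G$.

\begin{lemma}\label{symbol}
Let $W$ solve \eqref{Lz} or \eqref{profile} near $+\infty$. Suppose that $W=O(\xi^\mu)$, with $\mu\le0$ in the second case, and that $W'$ grows at most polynomially. Then $W$ is a symbol of order $\mu$ near $+\infty$.
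\end{lemma}

\begin{proof}
Suppose that $\phi$ grows at most polynomially and $\phi''-(\xi-b)\phi=O(\xi^\lambda)$, with $b$ real and bounded. Comparison with $C\xi^{\lambda-1}+\epsilon e^\xi$ gives $\phi=O(\xi^{\lambda-1})$. We apply this successively to $\phi=W^{(j+1)}$ with $\lambda=\mu-j$, using the equation differentiated $j$ times.
\end{proof}

\begin{lemma}\label{ends}
Let $|z|<Z$. There is a unique solution to \eqref{Lz} which decreases rapidly at $-\infty$. There is also $R=R(a,Z)$ such that for each $\beta\in\mathbb C$ there is a solution with $W'(R)=\beta$ which decreases rapidly at $+\infty$. These solutions are holomorphic in $z$ if $G$ is, and the bounds for all derivatives are locally uniform.
\end{lemma}

\begin{proof}
For $\xi\le-1$ let
\[
n(W)^2=|W''|^2+|\xi|\,|W'-zW/\xi|^2+|W|^2/|\xi|.
\]
The leading terms in the derivative cancel, and
\begin{equation}\label{propagator}
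|n(W)'|\le C|\xi|^{-1}n(W)+|G|.
\end{equation}
The propagator thus grows polynomially, and we can integrate from $-\infty$.

Near $+\infty$ we put $\phi=W'$, $W=-\int_\xi^\infty\phi$, and solve
\[
\phi''-\xi\phi=G-zW-(aW)',\qquad\phi(R)=\beta,
\]
in the norm $\|\phi\|=\sup_{\xi\ge R}\xi^l|\phi|$ with $l=4Z+2$. For large $R$ the maximum principle gives $\|\phi\|\le R^l|\beta|+2\sup\xi^{l-1}|\phi''-\xi\phi|$. Moreover
\[
\sup\xi^{l-1}|zW+(aW)'|\le(\tfrac14+cR^{-3})\|\phi\|,
\]
so the Neumann series converges.

By Lemma \ref{symbol}, $W$ is a symbol of order $1-l$. Hence $\xi W'-zW$ is a symbol of order $-2-l$. Since $l-1>Z$, integration from $+\infty$ shows that $W$ has order $-2-l$. We repeat this step indefinitely.
\end{proof}

For $\gamma>-1$ the generalized Scorer function of \cite{Ko} is
\[
\Hi_\gamma(\xi)=\frac1\pi\int_0^\infty\sigma^\gamma e^{\sigma\xi-\sigma^3/3}\,d\sigma.
\]
It satisfies $\Hi_\gamma'=\Hi_{\gamma+1}$ and $\Hi_\gamma\sim\pi^{-1/2}\xi^{\gamma/2-1/4}e^{\frac23\xi^{3/2}}$ as $\xi\to+\infty$. The function $\Hi_{m-1}$ solves \eqref{profile} with $f=0$ and has an expansion \eqref{expansion} at $-\infty$.

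\begin{lemma}\label{branch}
For $c>0$ there is a unique solution $v_c$ to \eqref{profile} near $-\infty$ with an expansion \eqref{expansion} and $c_0^-=c$. The quotient $v_c/c$ and its expansion depend continuously on $c\ge0$, and at $c=0$ the quotient is $\pi\Hi_{m-1}/\Gamma(m)$.
\end{lemma}

\begin{proof}
The equation determines $c_n^-/c$ recursively as a polynomial in $c^p$. We write $v/c$ as a long partial sum plus a remainder $W$. Then $W$ solves \eqref{Lz} with $a=0$ and $z=-m$. The source consists of a term of high order of decay and a term which is Lipschitz with respect to $n(W)$, with constant $O(|\xi|^{-5/2})$.

By \eqref{propagator}, integration from $-\infty$ is a contraction on a half line in a norm $\sup|\xi|^ln(W)$ with $l$ large. This is uniform for bounded $c$. By uniqueness the solution does not depend on the length of the partial sum. The equation gives the bounds for higher derivatives.
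\end{proof}

\section{The shooting argument}\label{sec:shooting}

In this section $p>4$ is real, so that $0<m<1/2$. We continue $v=v_c$ up to its first zero, if there is one. Let $F(v)=v^{p+2}/(p+2)$ and
\[
g=v''+f(v)-\xi v,\qquad h=2gv+\xi v^2-2F(v)-v'^2.
\]
These quantities encode the conservation of $\int u$ and $\int u^2$ for gKdV:
\begin{equation}\label{gh}
g'=-(1-m)v,\qquad h'=-(1-2m)v^2.
\end{equation}
The function $\Xi(\xi,w)=-h/2+gw+\xi w^2/2-F(w)$ satisfies
\begin{equation}\label{Xi}
\Xi(\xi,v)=\tfrac12v'^2,\quad\Xi_w(\xi,v)=v'',\quad\Xi_\xi=\tfrac12(w-v)\big(w-(1-2m)v\big).
\end{equation}
On a bounded interval, \eqref{gh} and $\Xi(\xi,v)\ge0$ give $F(\max v)\lesssim1+\max v^2$. So $v$ exists as long as it is positive. Let $\mathcal A$ be the set of all $c>0$ for which $v_c$ has a zero.

\subsection{The first zero is simple}

\begin{lemma}\label{simple}
If $c\in\mathcal A$ then the first zero of $v_c$ is simple. In particular $\mathcal A$ is open and the first zero depends continuously on $c$.
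\end{lemma}

\begin{proof}
We have
\[
h-gv=vv''-v'^2+vf(v)-2F(v),\qquad(h-gv)'=mv^2-gv'.
\]
Near $-\infty$ the function $h-gv$ is positive and of size $|\xi|^{-2m-2}$, and $g\approx c|\xi|^{1-m}$. Let $(-\infty,\xi_1)$ be the maximal interval on which $v>0$, $g>0$ and $h>gv$. There we set $w=h/g$, $\theta=v/w\in(0,1)$ and
\[
\mathcal M=\frac{g^4}{2h}+\frac{\xi g^2}2-\frac{g^2w^p}{p+2}+\frac{m^2v^2}2+\Big((1-m)g-\frac hv\Big)v'.
\]
We differentiate and use \eqref{gh}, $v''=g+\xi v-f(v)$ and the formula for $h-gv$. The terms containing $\xi$ or $vv'$ cancel, and
\[
\mathcal M'=-\frac{g^2(1-\theta)^2}{2\theta^2}\big(2+2\theta-(1-2m)\theta^2\big)+\frac{gvw^p}{p(p+2)}\Pi(\theta),
\]
where
\[
\Pi(\theta)=p^2\theta^{p-1}-(p^2-4)\theta^p+p(p-4)\theta-(p-2)^2.
\]
Now $\Pi(0)<0$, $\Pi(1)=\Pi'(1)=0$ and
\[
\Pi''=p(p-1)(p-2)\theta^{p-3}\big(p-(p+2)\theta\big).
\]
So $\Pi$ is first convex and then concave, and $\Pi\le0$ on $[0,1]$. Hence $\mathcal M'<0$.

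We can also write
\begin{equation}\label{M2}
\mathcal M=g^2\Big(\frac{\Xi(\xi,w)}{w^2}-\frac{\Xi(\xi,v)}{v^2}\Big)+\frac{(gv'-mv^2)^2}{2v^2}-(h-gv)\frac{v'}v.
\end{equation}
As $\xi\to-\infty$ we have $w-v=O(v|\xi|^{-3})$. For $b$ between $v$ and $w$,
\[
\d_b\big(\Xi(\xi,b)/b^2\big)=b^{-3}\big(h-gb-bf(b)+2F(b)\big)=O(v^{-1}|\xi|^{-2}).
\]
The first bracket in \eqref{M2} is therefore $O(|\xi|^{-5})$, and $\mathcal M\to0$. So $\mathcal M$ is negative and decreasing on $(-\infty,\xi_1)$.

Suppose that $g$ is positive at the first zero of $v$. Then $\xi_1$ is finite and $g(\xi_1)>0$. By \eqref{gh} and $\theta<1$, the function $hg^{-(1-2m)/(1-m)}$ increases up to $\xi_1$, so $h(\xi_1)>0$. Since $h=-v'^2$ at a zero of $v$, we have $v(\xi_1)>0$. Hence $\theta=1$ at $\xi_1$, and \eqref{M2} gives $\mathcal M(\xi_1)\ge0$, a contradiction.

Thus $v''=g\le0$ at the first zero. If also $v'=0$ there, then positivity to the left forces $v''=0$, and $v$ would vanish identically.
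\end{proof}

\subsection{Small amplitudes}
For small $c$ the solution follows the Scorer function and then a soliton, as in \cite{Ko}.

\begin{lemma}\label{small}
All sufficiently small $c$ belong to $\mathcal A$.
\end{lemma}

\begin{proof}
By Lemma \ref{branch} we can fix a large $\xi_0$ such that for all small $c$, at $\xi_0$,
\[
v''>\tfrac12\sqrt\xi\,v',\qquad v'>\tfrac14\sqrt\xi\,v>0,\qquad h<0.
\]
As long as $f'(v)\le\xi/2$ we have $v'''\ge\xi v'/2$, and the inequalities for $v$ persist. So there is a first $\xi_c>\xi_0$ with $f'(v)=\xi/2$, and $\xi_c\to\infty$ as $c\to0$. By \eqref{gh}, at $\xi_c$ we have $|g|\lesssim v/\sqrt{\xi_c}$ and $0<-h\lesssim v^2/\sqrt{\xi_c}$.

We rescale by
\[
\sigma=\sqrt{\xi_c}(\xi-\xi_c),\quad v=\xi_c^{1/p}V,\quad g=\xi_c^{1+1/p}G,\quad h=-\xi_c^{1+2/p}H,\quad\epsilon=\xi_c^{-3/2}.
\]
Then $G(0)=O(\epsilon)$, $0<H(0)=O(\epsilon)$, and
\[
\begin{gathered}
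V''=G+(1+\epsilon\sigma)V-f(V),\qquad V'^2=H+2GV+(1+\epsilon\sigma)V^2-2F(V),\\
G'=-(1-m)\epsilon V,\qquad H'=(1-2m)\epsilon V^2.
\end{gathered}
\]
As $c\to0$, $V$ converges on compact intervals to a translate of the soliton. Hence there is a fixed $S>0$ such that, for small $c$ and at $\sigma=S$,
\[
V'<-V/2,\quad 4F(V)<V^2,\quad H\ge c_0\epsilon,\quad G=O(\epsilon),
\]
with $c_0>0$. For $\sigma\ge S$, as long as $V>0$ and $V'\le-V/4$, the integral of $V$ is bounded and $G=O(\epsilon)$. Therefore
\[
V'^2\ge c_0\epsilon-4G^2+V^2/4\ge c_0\epsilon/2+V^2/4,
\]
and $V$ reaches zero.
\end{proof}

\subsection{Trapped solutions}

\begin{lemma}\label{trap}
For $\delta>0$ there is $\Lambda$ such that the following holds. If at some point
\begin{equation}\label{trapped}
f'(v)>\Lambda,\qquad-\delta^{-1}<\xi/f'(v)<1-\delta,\qquad|v'|+|v''|<v,
\end{equation}
then $v$ stays positive to the right of this point.
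\end{lemma}

\begin{proof}
Let $w(\xi)$ be the solution to $f(w)-\xi w=g$ which is close to $v$, and put
\[
d=v-w,\quad q=f'(w)-\xi,\quad\zeta=\frac\xi{f'(w)},\quad A^2=\frac{v'^2+qd^2}{w^{p+2}},\quad\epsilon=w^{-3p/2}.
\]
We work in the region where $\zeta$ lies in a fixed compact subinterval of $(-\infty,1)$ and $A$ and $\epsilon$ are small. There $q\approx w^p$, $d=O(Aw)$ and $v'=O(Aw^{1+p/2})$. Initially $A$ and $\epsilon$ tend to zero as $\Lambda\to\infty$.

Let a dot denote $q\,\frac{d}{d\xi}$. By \eqref{gh}, $\dot w=mw-(1-m)d$, so
\begin{equation}\label{slow}
\dot w=(m+O(A))w,\qquad\dot\zeta=1-3\zeta+O(A).
\end{equation}
By \eqref{Xi}, the function $\Delta=\Xi(\xi,w(\xi))$ satisfies
\[
2\Delta=w^{p+2}(A^2+O(A^3)),\qquad\Delta'=(\tfrac12-m)d^2-mwd.
\]
Moreover $v''=-qd-\frac12f''(w)d^2+O(A^3w^{p+1})$. We define
\[
b=\frac12-m+\frac1{1-\zeta},\qquad\tilde\Delta=\Delta-\frac{mw}qv'+\frac b{2q}\,d\,v'.
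\]
Since $mwf''(w)/(2q)=1/(1-\zeta)$ and $q'=O(1)$, we get
\[
\tilde\Delta'=\frac b{2q}(v'^2+qd^2)+O\big((A^3+A\epsilon)w^2\big).
\]
Thus $E=2\tilde\Delta/w^{p+2}=A^2+O(A^3+A\epsilon)$ satisfies
\begin{equation}\label{damping}
\dot E=\Big(\frac1{1-\zeta}-\frac32-3m\Big)E+O(A^3+A\epsilon).
\end{equation}

Suppose that $A\le A_0$ with $A_0$ small. By \eqref{slow}, $\epsilon$ decreases and $\zeta$ stays in its interval. After a bounded time, measured by $d\xi/q$, $\zeta$ is and remains close to $1/3$. From then on the bracket in \eqref{damping} is less than $-2m$. Hence $A$ is bounded by a constant times the initial value of $A+\epsilon$. For large $\Lambda$ this improves $A\le A_0$. So $v=w(1+O(A))$ remains positive.
\end{proof}

We call $c$ \emph{trapped} if $v_c$ satisfies \eqref{trapped}, for some $\delta$, at a point to the left of which it is positive. This is an open condition, and trapped values do not belong to $\mathcal A$.

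\begin{lemma}\label{cases}
There is $\xi_1$, independent of $c$, such that $c$ is trapped in each of the following cases.
\begin{enumerate}
\item $c$ is sufficiently large.
\item $v_c>0$ on $(-\infty,\xi_*]$ and $v_c'(\xi_*)=v_c''(\xi_*)=0$ for some $\xi_*\ge\xi_1$.
\item $v_c>0$ on $\R$ and $v_c'\ge0$ near $+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $E=v''^2+(f'(v)-\xi)v'^2-2mvv'$ tends to zero at $-\infty$, and
\[
E'=(f''(v)v'-1-2m)v'^2.
\]
As long as $E<0$ and $4f'(v)\le-\xi$ we have
\[
0<v'<2mv/|\xi|,\qquad|v''|<mv|\xi|^{-1/2},
\]
and hence $f''(v)v'\le1$. So $E$ stays negative up to the first point $\xi_c<0$ at which $4f'(v)=-\xi$.

For $\xi\le\min\{\xi_c,-4\}$ we have $g\approx|\xi|v$ and
\[
(g|\xi|^{m-1})'=(1-m)|\xi|^{m-2}(v''+f(v))\ge-C|\xi|^{-5/2}\,g|\xi|^{m-1}.
\]
Thus $v\ge c|\xi|^{-m}/C$ there, with $C$ independent of $c$. It follows that $\xi_c\to-\infty$ as $c\to\infty$, and \eqref{trapped} holds at $\xi_c$.

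(2) Let $v_*=v(\xi_*)$. It suffices to prove $f'(v_*)>(1+\delta)\xi_*$ for some fixed $\delta>0$ and all large $\xi_*$.

Suppose first that $|f'(v_*)-\xi_*|\le\delta\xi_*$, and let $\bar v$ be the maximum of $v$ on $(-\infty,\xi_*]$. By \eqref{Xi}, $\Xi(\cdot,\bar v)$ is nondecreasing there, so $\Xi(\xi_*,\bar v)\ge0$. The function $\Xi(\xi_*,\cdot)$ has a double zero at $v_*$ and second derivative $\xi_*-f'$. Hence $\bar v\le(1+C\delta)v_*$. At $\xi=(1-\lambda)\xi_*$ we obtain
\[
\begin{split}
v''&\le g(\xi_*)+(1-m)\lambda\xi_*\bar v+\max_{w>0}(\xi w-f(w))\\
&\le\xi_*v_*\big(-m\lambda+C\lambda^2+C\delta\big).
\end{split}
\]
We fix a small $\lambda_0$ and then $\delta\ll\lambda_0$. Then $v''\le-m\lambda_0\xi_*v_*/2$ for $\lambda_0\le\lambda\le2\lambda_0$. For large $\xi_*$ this contradicts $0<v\le2v_*$.

Suppose next that $f'(v_*)\le(1-\delta)\xi_*$. We consider $\phi=v'$ as a function of $\sigma=\xi_*-\xi\in[0,1]$. It solves
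\[
\phi_{\sigma\sigma}=(\xi-f'(v))\phi+mv
\]
with vanishing initial data. So $\phi$ is positive and increasing, $v$ decreases with $\sigma$, and $\xi-f'(v)\ge\kappa^2:=\delta\xi_*/2$. While $v\ge v_*/2$ we have
\[
\phi\ge\frac{mv_*}{2\kappa^2}(\cosh\kappa\sigma-1).
\]
For large $\xi_*$ the solution therefore drops to $v_*/2$ before $\sigma=1/2$, and to zero before $\sigma=1$. This is again a contradiction.

(3) By \eqref{gh} and $\Xi(\xi,v)\ge0$ we have $v^p\lesssim\xi$. For a small fixed $\lambda$ there are thus arbitrarily large intervals $I=[\xi_*,(1+\lambda)\xi_*]$ with $\int_Iv'\le\lambda v_*$, where $v_*=v(\xi_*)$. We test
\[
v'''+(f'(v)-\xi)v'=mv
\]
with a smooth function $0\le\chi\le1$ supported in $I$, with $\int\chi\ge|I|/2$ and $|\chi''|\lesssim|I|^{-2}$. This gives $\sup_I(f'(v)-\xi)\ge m\xi_*/3$. On $I$ both $f'(v)$ and $\xi$ vary by a factor $1+O(\lambda)$. So $f'(v)\ge(1+m/4)\xi$ on $I$.

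In the middle third of $I$ there is a point $\xi_0$ with $v'\le3v_*/\xi_*$. At a minimum of $v'+v_*(\xi-\xi_0)^2$ on $I$ we have $|v'|+|v''|\lesssim v_*\xi_*^{-1/2}$, and \eqref{trapped} holds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}
The set $\mathcal A$ is open, nonempty and bounded. Let $c^*$ be the upper endpoint of one of its components. Then $v=v_{c^*}$ is positive on $\R$, and $c^*$ is not trapped. By Lemma \ref{cases} all critical points of $v$ in $[\xi_1,\infty)$ are nondegenerate.

Suppose that there are infinitely many of them, and choose $\xi_2\ge\xi_1$ with $v'(\xi_2)\ne0$. For $c$ slightly smaller than $c^*$ we count the critical points of $v_c$ between $\xi_2$ and the first zero. They are nondegenerate by Lemma \ref{cases}, and the endpoints are not critical, by the choice of $\xi_2$ and Lemma \ref{simple}. So their number is locally constant, hence constant. But it tends to infinity as $c\to c^*$, a contradiction.

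Thus $v$ is monotone near $+\infty$. By Lemma \ref{cases}(3) it is decreasing, and hence bounded. By \eqref{gh} and \eqref{Xi}, $v'^2\lesssim\xi$, so $v$ is a symbol of order $0$ by Lemma \ref{symbol}. We integrate
\[
(\xi^mv)'=\xi^{m-1}\big(v'''+f(v)'\big)
\]
and find $v=O(\xi^{-m})$. By Lemma \ref{symbol} again, $v$ is a symbol of order $-m$. Repeated integration of the same identity yields \eqref{expansion} at $+\infty$. \qed

\section{The linearized operator}\label{sec:linear}

In this section $\tau>0$ is an independent variable and $\xi=-x\tau^{-1/3}$. Let $\mathcal H^{\nu,\kappa}$ be the space of finite sums
\[
w(\tau,x)=\tau^{\nu/3}\sum_{l=0}^L(\log\tau)^lW_l(\xi),\qquad W_l\in C^\infty(\R),
\]
with the following two properties.
\begin{enumerate}
\item $w$ extends smoothly to $\tau=0$, $x<0$.
\item Near $\xi=-\infty$, that is on the side $x>0$, the $W_l$ are symbols of order $\kappa+\epsilon$ for every $\epsilon>0$.
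\end{enumerate}
By \eqref{expansion}, $u_0\in\mathcal H^{-m,-m}$.

The function $w$ is annihilated by $(3\tau\d_\tau+x\d_x-\nu)^{L+1}$. So its Taylor series at $\tau=0$, $x<0$ has the form
\begin{equation}\label{taylor}
\sum_{n\ge0}\tau^n|x|^{\nu-3n}P_n(\log|x|),
\end{equation}
with polynomials $P_n$ of degree at most $L$. If the series vanishes, the $W_l$ decrease rapidly at $+\infty$. Conversely, Borel's construction with cutoffs in $\xi$ shows that every such series belongs to an element of $\mathcal H^{\nu,\kappa}$ which vanishes for $\xi\le1$.

The linearization of gKdV at $u_0$ is
\[
\mathcal Pw=-3w_\tau+w_{xxx}+(f'(u_0)w)_x.
\]
With $a=f'(v)$ in \eqref{Lz} we have $\mathcal P(\tau^{z/3}W)=-\tau^{z/3-1}L_zW$.

\begin{prop}\label{solve}
\begin{enumerate}
\item If $\kappa>0$ and $g\in\mathcal H^{\nu-1,\kappa-1}$, there is $w\in\mathcal H^{\nu,\kappa}$ with $w_x=g$.
\item If $\kappa\ge\nu$ and $g\in\mathcal H^{\nu-3,\kappa}$, there is $w\in\mathcal H^{\nu,\kappa}$ with $\mathcal Pw=g$.
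\end{enumerate}
\end{prop}

\begin{proof}
(1) We integrate the Taylor series of $g$ term by term and apply Borel's construction. The remainder decreases rapidly at $\xi=+\infty$, and we integrate it from there.

(2) \emph{Step 1: Reduction to Schwartz functions.} For $x<0$ the coefficients of $\mathcal P$ are smooth up to $\tau=0$, and their Taylor series contain no logarithms. So $\mathcal Pw=g$ has a formal solution \eqref{taylor} with $P_0=0$. After subtracting its Borel sum we may assume that the coefficients $G_l$ of $g$ decrease rapidly at $+\infty$.

Near $-\infty$ the equation $-3w_\tau=g$ is the triangular system
\[
\xi W_l'-\nu W_l=G_l+3(l+1)W_{l+1}.
\]
If the $G_l$ have order $\kappa'+\epsilon$ for all $\epsilon>0$, it has a solution of the same order. To see this we integrate from $\xi=-1$ if $\kappa'\ge\nu$, and from $-\infty$ otherwise. The remaining terms in $\mathcal Pw$ have order $\kappa'-3+\epsilon$. We iterate and sum asymptotically. By linearity we are left with $g=\tau^{\nu/3-1}(\log\tau)^lG(\xi)$ for a Schwartz function $G$.

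\emph{Step 2: A meromorphic inverse.} Let $|z|<Z$ with $Z$ large. At either end, $L_zW=0$ has a formal solution $|\xi|^z\sum_nb_n^\pm(z)|\xi|^{-3n}$ with $b_0^\pm=1$ and polynomial coefficients $b_n^\pm$. Borel's construction and Lemma \ref{ends} give exact solutions $H_\pm(z)$ with these expansions at $\pm\infty$. They are the analogues of Scorer's functions.

Lemma \ref{ends} also provides a homogeneous solution $H_0(z)\ne0$ which decreases rapidly at $+\infty$. It further provides solutions $W_\pm(z)$ to $L_zW=G$ which decrease rapidly at $\pm\infty$. All these functions are holomorphic in $z$. We look for
\[
W_z=W_-+\beta_-H_-=W_++\beta_+H_++\beta_0H_0.
\]
This is a linear system for $(\beta_-,\beta_+,\beta_0)$ whose determinant is the Wronskian of $H_-,H_+,H_0$.

If the Wronskian vanishes at a real $z<-1/2$, then $L_z$ has a nontrivial real null function $W$ which is a symbol of order $z$ on $\R$. But
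\[
0=\int WL_zW\,d\xi=\int\Big(z+\frac12+\frac{a'}2\Big)W^2\,d\xi
\]
is impossible if $z$ is sufficiently negative. So the Wronskian does not vanish identically, and $W_z$ is meromorphic.

\emph{Step 3: Residues.} We integrate over a small circle around $\nu$ and set
\[
w=-\operatorname{Re}\frac{3^l\,l!}{2\pi i}\oint\frac{\tau^{z/3}W_z(\xi)}{(z-\nu)^{l+1}}\,dz.
\]
By Cauchy's formula $\mathcal Pw=g$. The residue is $\tau^{\nu/3}$ times a polynomial in $\log\tau$ whose coefficients are functions of $\xi$. Each $\tau^{z/3}W_z$ is smooth up to $\tau=0$, $x<0$, and the circle can be taken arbitrarily small. Hence $w\in\mathcal H^{\nu,\nu}\subset\mathcal H^{\nu,\kappa}$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

We now prove Theorem \ref{approx}. Given $s$ and $N$, we choose
\[
J=s+6N+9,\qquad M=(2N+1)(J+2),\qquad k\ge\frac{J+3}{2\eta}.
\]
After that we choose a large integer $K$, and finally a large integer $n_0$. We work in the region $|x|\le3$, $|y|\le1/2$, $-1/100\le t<0$, where $\tau=y^{2k}-3t\le1/8$. Let
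\[
\rho=\tau^{1/3}+|x|,\qquad\varrho=\tau^{1/3}+\max\{x,0\}.
\]

\subsection{The expansion at the singular point}
Let $\mathcal X^{d,\kappa}$ consist of the finite sums $\sum_{j\ge0}y^jw_j(\tau,x)$ with $w_j\in\mathcal H^{d-3j/(2k),\kappa}$. In the variables $(\tau,x,y)$ the derivative $\d_t$ becomes $-3\d_\tau$, and $\d_y$ becomes $\d_y+2ky^{2k-1}\d_\tau$. Multiplication therefore adds the indices, and
\[
\d_x:\mathcal X^{d,\kappa}\to\mathcal X^{d-1,\kappa-1},\qquad\d_y:\mathcal X^{d,\kappa}\to\mathcal X^{d-3/(2k),\kappa}.
\]
Since $|y|^{2k}\le\tau$, every $w\in\mathcal X^{d,\kappa}$ satisfies, for all $\epsilon>0$,
\begin{align}
|\d_t^a\d_x^b\d_y^cw|&\lesssim\rho^{d-3a-b-\frac{3c}{2k}-\epsilon}&&\text{if }x\le0,\label{left}\\
|\d_x^b\d_y^cw|&\lesssim\tau^{\frac{d-\kappa}3-\frac c{2k}-\epsilon}\rho^{\kappa-b}&&\text{if }x\ge0.\label{right}
\end{align}
For $u_0$ we can take $\epsilon=0$.

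Let $d_n=-m+n(4-3/k)$. We construct $u_n\in\mathcal X^{d_n,d_n}$ recursively for $n\ge1$ by
\[
\d_x\mathcal Pu_n=-\d_y^2u_{n-1}-\d_x^2\sum u_{n_1}\cdots u_{n_{p+1}}.
\]
The sum runs over $n_1+\dots+n_{p+1}=n$ with all $n_i<n$.

Since $d_{n-1}+1>0$, Proposition \ref{solve}(1) gives a primitive of $\d_y^2u_{n-1}$ in $\mathcal X^{d_n-3,d_{n-1}+1}$. The $x$ derivative of the sum lies in $\mathcal X^{d_n-3,d_n-3}$. Both spaces are contained in $\mathcal X^{d_n-3,d_n}$, and we apply Proposition \ref{solve}(2) to each power of $y$.

Let $u^A=u_0+\dots+u_{n_0}$ and $\nu=d_{n_0}-1$. The error $\mathcal E(u^A)$ consists of $\d_y^2u_{n_0}$ and of the second $x$ derivatives of the products with $\sum n_i>n_0$. It is a finite sum of elements of spaces $\mathcal X^{d,\kappa}$ with
\begin{equation}\label{errorA}
\nu<d\le\kappa\le d+3/k.
\end{equation}
By \eqref{left}, \eqref{right} and the choice of $k$, the function $u=u^A$ satisfies
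\begin{equation}\label{adm}
|\d_x^b\d_y^cu|\lesssim|t|^{-\eta}\rho^{-m-b},\qquad|\d_x^b\d_y^c(u-u_0)|\lesssim|t|^{-\eta}\rho^{-b}
\end{equation}
for $b+c\le J$.

\subsection{The cutoff on the left}
An error on the left would reach the singular point through $\d_x^{-1}$. We remove the error of the cutoff by reading $\mathcal E(u)=0$ as an evolution equation in $y$, which is local in $x$.

Let $\chi(x)$ be a smooth function which is $0$ for $x\le-2$ and $1$ for $x\ge-1$. On $\Gamma=\{x\le-\tau^{1/3}\}$ let $\mathcal G(j,\lambda)$ be the class of smooth functions which vanish for $x\le-2$ and satisfy
\[
|\d_t^a\d_x^b\d_y^cw|\lesssim|y|^{\max\{j-c,0\}}|x|^{\lambda-3a-b-c}
\]
for all $a,b,c$. By \eqref{left} and \eqref{errorA}, $\chi u^A\in\mathcal G(0,-m)$ and $\mathcal E(\chi u^A)\in\mathcal G(0,\nu)$.

Suppose that $u\in\mathcal G(0,-m)$ and $\mathcal E(u)\in\mathcal G(j,\lambda)$ with $\lambda\ge0$. The set $\Gamma$ is star-shaped in $y$, so we can define
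\[
w=-\int_0^y(y-y')\,\mathcal E(u)(t,x,y')\,dy'\in\mathcal G(j+2,\lambda).
\]
Then
\[
\mathcal E(u+w)=\Big(w_t+w_{xxx}+\big(f(u+w)-f(u)\big)_x\Big)_x\in\mathcal G(j+2,\lambda-4).
\]
After $K$ steps we have a correction $w^B\in\mathcal G(0,\nu-4K)$ with
\[
\mathcal E(\chi u^A+w^B)\in\mathcal G(2K,\nu-4K).
\]

Let $\vartheta(\xi)$ be $0$ for $\xi\le1$ and $1$ for $\xi\ge2$. Let $\chi_1(y)$ be $1$ for $|y|\le1/4$ and supported in $|y|<1/2$. We define
\[
u^B=\chi_1(y)\big(\chi u^A+\vartheta(\xi)w^B\big).
\]
If $3(2K-J)\ge2kM$ and $\nu\ge M+4K+J+4$, then $u^B$ satisfies \eqref{adm}, and
\begin{equation}\label{errorB}
|\d^\alpha\mathcal E(u^B)|\lesssim|t|^{-\eta}\varrho^M\qquad\text{for }|\alpha|\le J.
\end{equation}
We check \eqref{errorB} in four regions.
\begin{itemize}
\item For $|y|\ge1/4$, both $\tau$ and $\varrho$ are bounded below and all derivatives are bounded. In the other three regions we assume $|y|\le1/4$.
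\item For $\xi\ge2$ the error is $O(|y|^{2K-J})$, and $|y|\le\varrho^{3/(2k)}$.
\item For $0\le\xi\le2$ we have $\rho\approx\varrho$, and the error is $O(\rho^{\nu-4K-4-J})$.
\item For $x\ge0$ we have $\rho=\varrho$, and we use \eqref{right} and \eqref{errorA}.
\end{itemize}

\subsection{Improving the error in time}
Let $\d_x^{-1}=\int_{-\infty}^x$ and
\[
\mathcal R(u)=\d_x^{-1}\mathcal E(u)=u_t+u_{xxx}+f(u)_x+\d_x^{-1}u_{yy}.
\]
The function $\varrho$ is nondecreasing in $x$ and in $|t|$. So \eqref{errorB} holds for $\mathcal R(u^B)$ as well.

Suppose that $u$ is supported in $x\ge-2$, $|y|\le1/2$, and satisfies \eqref{adm} up to some order $J'\le J$. Suppose also that
\[
|\d^\alpha\mathcal R(u)|\lesssim|t|^\mu\varrho^{M'}\qquad\text{for }|\alpha|\le J',
\]
where $\mu\ge-\eta$ and $M'\ge J+2$. Then $w=\int_t^0\mathcal R(u)\,dt'$ satisfies the same bound with $\mu+1$ in place of $\mu$. It has the same support property, and $u+w$ again satisfies \eqref{adm} up to order $J'$. The new error is
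\[
\mathcal R(u+w)=w_{xxx}+\big(f(u+w)-f(u)\big)_x+\d_x^{-1}w_{yy}.
\]
By \eqref{adm} and $\rho\ge\varrho$, its derivatives up to order $J'-3$ are
\[
O\big(|t|^{\mu+1-p\eta}\varrho^{M'-J-2}\big).
\]

Each step gains more than half a power of $|t|$. After $2N+1$ steps we arrive at a function $u^C$ on $x\le3$ which satisfies \eqref{adm} up to order $s+6$, and
\begin{equation}\label{errorC}
|\d^\alpha\mathcal R(u^C)|\lesssim|t|^N\qquad\text{for }|\alpha|\le s+6.
\end{equation}

\subsection{The cutoff on the right}
Let $\psi=\d_x^{-2}u^C$. We choose $\chi_2(x)$ equal to $1$ for $x\le2$ and to $0$ near $x\ge3$, and set $\Psi=\chi_2\psi$. For $x\le2$ we have $\tilde u=u^C$ and $r=\d_x^{-1}\mathcal R(u^C)$. So the first half of \eqref{rbound} follows from \eqref{errorC}.

Since $\rho^{-m}$ is integrable in $x$ uniformly in $\tau$, \eqref{adm} shows that the derivatives of $\psi$ up to order $s+6$ are $O(|t|^{-\eta})$ on $1\le x\le3$. This gives the second half of \eqref{ubound}. The time derivative is
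\[
\psi_t=\d_x^{-2}\mathcal R(u^C)-u^C_x-\d_x^{-1}f(u^C)-\d_x^{-1}\psi_{yy}.
\]
On $2\le x\le3$ the largest term is $\d_x^{-1}f(u^C)$. Together with its derivatives up to order $s+2$, it is bounded by a constant times
\[
|t|^{-(p+1)\eta}\int_{-2}^3\rho^{-2-m}\,dx\lesssim|t|^{-\frac1{10}-\frac{1+m}3}\le|t|^{-2/3}.
\]
This proves the second half of \eqref{rbound}. Estimate \eqref{close} follows from \eqref{adm}, because $u_0$ and $\d_xu_0$ are bounded away from the origin.

It remains to check that $C_0$ does not depend on $N$ and $k$. We have $|\d_x^bu_0|\le C_b|t|^{-(m+b)/3}$ with constants determined by $v$. By \eqref{adm} and $\eta<m/3$, all derivatives $\d^\alpha u_0$ which involve $y$ and all derivatives $\d^\alpha(\tilde u-u_0)$ are $o(|t|^{-(m+|\alpha|)/3})$ as $t\to0$, for $x\le1$ and $|\alpha|\le s+1$. So \eqref{ubound} holds with $C_0=1+\max_{b\le s+1}C_b$ once $|t_0|$ is small. This completes the proof of Theorem \ref{approx}. \qed

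\end{document}
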